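# Fundamental groups of compact complex manifolds and the $\partial\bar\partial$-Lemma

Claude

*Autonomous unpublished manuscript*

## Introduction

The fundamental group separates Kähler geometry sharply from complex geometry. C. H. Taubes proved that every finitely presented group is the fundamental group of a compact complex threefold [Ta] (see also [PP]). Kähler groups, in contrast, are very special. For instance, a Kähler group is never a non-trivial free product, $\mathrm{SL}(n;\mathbb Z)$ with $n\ge3$, or an infinite $3$-manifold group [ABCKT], [DS].

A guiding problem of D. Angella's thesis [An] is to decide which properties of Kähler manifolds are due to the complex structure alone, and in particular to the $\partial\bar\partial$-Lemma. For a compact complex manifold $X$, set
$$\Delta^k(X):=\sum_{p+q=k}\left(h^{p,q}_{BC}+h^{p,q}_A\right)-2\,b_k .$$
D. Angella and A. Tomassini proved that $\Delta^k\ge0$, and that all the $\Delta^k$ vanish if and only if $X$ satisfies the $\partial\bar\partial$-Lemma [AT]. We ask what the vanishing of these numbers says about $\pi_1(X)$.

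By [DGMS], it forces $b_1$ to be even and $\pi_1(X)$ to be $1$-formal. Both conditions are empty when $b_1=0$. We prove that there is then no restriction at all.

**Theorem (see Corollary 3.3).** *Every finitely presented group with finite abelianization is the fundamental group of a compact complex threefold which satisfies the $\partial\bar\partial$-Lemma and admits a balanced metric.*

This is a special case of a result on arbitrary groups, which is optimal for manifolds without holomorphic $1$-forms (Proposition 3.2).

**Theorem (see Theorem 3.1).** *Every finitely presented group $G$ is the fundamental group of a compact balanced threefold with*
$$\Delta^2=\Delta^4=b_1(G),\qquad \Delta^k=0\quad\text{for }k\ne2,4 .$$

For $b_1>0$ we do not characterize the fundamental groups of $\partial\bar\partial$-manifolds. We do get a complete answer for closed orientable $3$-manifolds: exactly the groups of the rational homology spheres occur (Corollary 3.5).

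The closest earlier results are those of Taubes, whose threefolds are twistor spaces, and of M. G. Eastwood and M. A. Singer [ES], who computed the Frölicher spectral sequence of a twistor space. Some non-Kähler groups were also realized by H. Kasuya's solvmanifolds [Ks].

Twistor spaces do not suffice, for two reasons.

- The twistor space of $M^4$ has $h^{2,0}=0$ and $h^{0,2}=b^+(M)$. If $H^2(G;\mathbb R)\ne0=H^4(G;\mathbb R)$, then every $M$ with $\pi_1(M)=G$ has $b^+>0$.
- Even for $b_1=b^+=0$, degeneration of the spectral sequence depends on the kernel of a fourth-order operator [ES]. Taubes' theorem does not control this kernel.

We remove both obstacles by one operation, which replaces an elliptic curve with a Hopf surface. A surgery of this kind was used by Ma. Kato [Ka], and V. I. Arnold's linearization theorem was used for gluing by T. Koike and T. Uehara [KU]. The surgery imposes a relation on $\pi_1$ without changing $H^\bullet(\mathcal O)$. The main new point is that, when performed along suitably placed homologous curves, it also makes $H^3$ pure.

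The paper is organized as follows. Section 0 collects known results. Section 1 describes the surgery and its effect on cohomology. Section 2 constructs the required curves in twistor spaces. Section 3 contains the proofs of the theorems.

## 0. Preliminaries

This section fixes the notation and states the results we use. Manifolds are connected.

### 0.1. Cohomology of complex manifolds

Let $F^\bullet$ denote the Hodge filtration, on forms and on de Rham cohomology. We call $H^k_{dR}(X;\mathbb C)$ *pure* if it equals $F^p\oplus\bar F^{k-p+1}$ for every $p$.

The double complex of $X$ is a direct sum of squares and zigzags. If the Frölicher spectral sequence degenerates at $E_1$, the zigzags correspond to bases of the spaces $\mathrm{gr}_F^p\,\mathrm{gr}_{\bar F}^qH^k_{dR}$, and they have length $2|p+q-k|+1$ [St1]. Squares and zigzags of length one contribute nothing to the $\Delta^k$.

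Blowing up a smooth rational curve in a compact threefold does not change $\pi_1$, $H^3_{dR}$, or $H^{p,q}_{\bar\partial}$ for $p\ne q$. It adds the class of the exceptional divisor to $H^2_{dR}$ [St2].

We say that a compact complex threefold satisfies $(*)$ if
$$h^{1,0}=h^{2,0}=h^{3,0}=0,\qquad h^{0,2}=0,\qquad h^{0,1}=b_1. \tag{$*$}$$
By Serre duality, the only Hodge numbers that can then be non-zero are
$$h^{p,p},\qquad h^{0,1}=h^{3,2},\qquad h^{2,1}=h^{1,2}.$$
Since $h^{3,0}=h^{3,1}=0$, taking the $(2,1)$-component gives an isomorphism
$$J(X):=H^3\left(F^2\wedge^\bullet X,\,d\right)\simeq H^{2,1}_{\bar\partial}(X).$$
We denote by $R(X)\subseteq J(X)$ the real subspace of classes whose real part is $d$-exact.

### 0.2. Twistor spaces

**Theorem 0.1 ([Ta]).** *For every closed oriented $4$-manifold $M_0$ and every large $k$, the manifold $M_0\,\#\,k\,\overline{\mathbb{CP}}{}^2$ has an anti-self-dual metric.*

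The twistor space $\pi\colon Z\to M$ of an anti-self-dual $4$-manifold is the sphere bundle of $\wedge^+M$. It is a complex threefold, and the fibres are rational curves with normal bundle $N=\mathcal O(1)^2$ [AHS]. The fibres and their small deformations will be called *lines*. They form a connected complex manifold $\mathcal M$, with $T_\ell\mathcal M=H^0(\ell,N)$.

There are no holomorphic forms of positive degree on $Z$. Moreover $h^{0,1}(Z)=b_1(M)$ and $h^{0,2}(Z)=b^+(M)$ [Hi], [ES]. So $Z$ satisfies $(*)$ if $b^+(M)=0$.

### 0.3. Curves in threefolds

We use the standard deformation theory of maps, see [Ko, II.1, II.7], which holds equally for complex manifolds.

**Proposition 0.2.** *Let $f\colon B\to Z$ be a holomorphic map from a compact nodal curve, and let $D$ be an effective divisor in the smooth locus of $B$. Suppose $H^1(B,f^*TZ(-D))=0$. Then every small deformation of $(B,D)$ and of $f|_D$ extends to a deformation of $f$. The deformations fixing $(B,D,f|_D)$ form a manifold with tangent space $H^0(B,f^*TZ(-D))$.*

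Fix once and for all $a_1,a_2\in\mathbb C$ of modulus one and $c>0$ with
$$|a_1^{m_1}a_2^{m_2}-1|\ge c\,|m|^{-3}\qquad\text{for all }m\in\mathbb Z^2\setminus\{0\}. \tag{0.1}$$
Almost every pair $(a_1,a_2)$ satisfies this for some $c$.

A *marking* of an elliptic curve $C$ is a primitive class $\gamma\in\pi_1(C)$. Given a marking, write $C=\mathbb C^*/q^{\mathbb Z}$ with $|q|>1$, so that $\gamma$ is the image of the unit circle. Let $L_i$ be the line bundle of degree zero obtained from $\mathbb C^*\times\mathbb C$ by identifying $(\zeta,z)$ with $(q\zeta,a_iz)$. A marked elliptic curve in a threefold is *admissible* if its normal bundle is $L_1\oplus L_2$.

**Theorem 0.3 ([Ar], [IP]; see also [GS]).** *An admissible curve has a neighbourhood biholomorphic to a neighbourhood of the zero section of its normal bundle.*

## 1. Surgery along elliptic curves

In this section we replace admissible curves with Hopf surfaces, and we give a criterion for the resulting threefold to have pure cohomology in degree three.

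### 1.1. The surgery

Let $(C,\gamma)$ be admissible in a compact threefold $X$, and put $\|z\|:=\max\{|z_1|,|z_2|\}$. By Theorem 0.3, $C$ has the neighbourhoods
$$U_\varepsilon=\{(\zeta,z)\in\mathbb C^*\times\mathbb C^2:\|z\|<\varepsilon\}/\langle g\rangle,\qquad g(\zeta,z)=(q\zeta,a_1z_1,a_2z_2).$$
Define
$$U'_\varepsilon=\{(u,s)\in(\mathbb C^2\setminus\{0\})\times\mathbb C:\|su\|<\varepsilon\}/\langle g\rangle,\qquad g(u,s)=(qa_1u_1,qa_2u_2,s/q).$$
The divisor $H=\{s=0\}$ is a Hopf surface. The formulas $u=\zeta z$, $s=1/\zeta$ identify $U_\varepsilon\setminus C$ with $U'_\varepsilon\setminus H$. The function $\|z\|=\|su\|$ maps both $U_\varepsilon$ and $U_\varepsilon'$ properly onto $[0,\varepsilon)$. Hence
$$X':=(X\setminus C)\cup U'_\varepsilon$$
is a compact complex threefold.

Removing $C$ does not change the fundamental group, and the meridian of $H$ is homotopic to $\gamma^{-1}$ in $U_\varepsilon$. Therefore
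$$\pi_1(X')=\pi_1(X)/\langle\!\langle\gamma\rangle\!\rangle. \tag{1.1}$$

**Lemma 1.1.** *For all $p$ and $j$, the restrictions*
$$H^j(U_\varepsilon,\Omega^p)\to H^j(C,\Omega^p_C),\qquad H^j(U'_\varepsilon,\Omega^p)\to H^j(H,\Omega^p_H)$$
*are isomorphisms.*

*Proof.* Let $\mathcal K$ be the kernel of the restriction map of sheaves. We show that it has no cohomology. By the long exact sequence of a $\mathbb Z$-covering, it suffices to show that $g^*-1$ is bijective on the cohomology of $\mathcal K$ on the covering.

The covering of $U'_\varepsilon$ is the union of the $g$-invariant Stein Reinhardt domains $\{u_1\ne0\}$ and $\{u_2\neq0\}$. On these and on their intersection, the sections of $\mathcal K$ are Laurent series. Their terms are monomials $u^ms^n$ with $n\ge1$, multiplied by products of logarithmic differentials of the coordinates.

On such a term, $g^*$ acts by
$$\lambda=q^{m_1+m_2-n}a_1^{m_1}a_2^{m_2}.$$
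If $m_1+m_2\ne n$, then $|\lambda-1|\ge1-|q|^{-1}$. Otherwise $m\ne0$, and (0.1) applies. So division by $\lambda-1$ multiplies the coefficients by factors of polynomial growth, and this preserves convergence on an open Reinhardt domain. Thus $g^*-1$ is bijective on the Čech complex.

The covering of $U_\varepsilon$ is itself a Stein Reinhardt domain. The relevant monomials are $\zeta^kz^m$ with $m\ne0$, and the same argument applies. ∎

### 1.2. A criterion for purity

Let $X$ satisfy $(*)$. Let $C_1,\dots,C_k$ be disjoint admissible curves, and set
$$K:=\mathbb R^k\Big/\Big\{\Big(\int_{C_i}\beta\Big)_i:[\beta]\in H^2_{dR}(X;\mathbb R)\Big\}.$$
For $[\omega]\in R(X)$, write $\operatorname{Re}\omega=d\sigma$ with $\sigma$ real, and define
$$\rho\colon R(X)\to K,\qquad\rho[\omega]:=\Big[\Big(\int_{C_i}\sigma\Big)_i\Big].$$
This does not depend on the representative $\omega$, because $(2,0)$-forms vanish on curves.

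**Proposition 1.2.** *Suppose that the markings of the $C_i$ are torsion in $H_1(X;\mathbb Z)$ and that $\rho$ is bijective. Let $X'$ be obtained by surgery along all the $C_i$. Then $X'$ satisfies $(*)$, its Frölicher spectral sequence degenerates at $E_1$, and $H^j_{dR}(X';\mathbb C)$ is pure for $j=2,3,4$.*

*Proof.* Put $Y:=X\setminus\bigcup C_i=X'\setminus\bigcup H_i$. The compactly supported forms on $Y$ form a subcomplex of the forms on $X$, and of the forms on $X'$. The quotients are the germs of forms along $\bigcup C_i$ and $\bigcup H_i$, whose Dolbeault cohomology is given by Lemma 1.1.

`Claim 1` – *$X'$ satisfies $(*)$.*

Holomorphic forms on $X'$ extend from $Y$ to $X$ by Hartogs' theorem, so those of positive degree vanish. Curves and surfaces carry no holomorphic $3$-forms, so
$$H^j(X,\Omega^3)\simeq H^j_c(Y,\Omega^3)\simeq H^j(X',\Omega^3).$$
By Serre duality, $h^{0,j}(X')=h^{0,j}(X)$. Finally $b_1(X')=b_1(X)$, by (1.1).

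`Claim 2` – *Let $S_i\subset Y$ be a small sphere linking $C_i$, and put $m_i(\omega):=\int_{S_i}\omega$. Then $J(X)\simeq H^3(F^2\wedge^\bullet_cY)$, and there is an exact sequence*
$$0\to J(X)\to J(X')\xrightarrow{\ m\ }\mathbb C^k .$$

By Lemma 1.1, the complex $F^2\wedge^\bullet U_\varepsilon$ is acyclic. This gives the first assertion.

By the same lemma, $H^j(F^2\wedge^\bullet U'_\varepsilon)\simeq H^{j-2}(H,\Omega^2_H)$. This space is zero for $j=2$ and one-dimensional for $j=3$. The Bochner–Martinelli form in the variable $u$ is a closed $g$-invariant $(2,1)$-form with non-zero integral over $S_i$. So it generates the space for $j=3$, and $m_i$ identifies that space with $\mathbb C$. The long exact sequence of $Y\subset X'$ proves the claim.

`Claim 3` – *$R(X')=0$.*

Claim 2 gives a map $\jmath\colon J(X)\to H^3_c(Y;\mathbb C)$. Since $b_2(H_i)=0$, the map $H^3_c(Y;\mathbb C)\to H^3_{dR}(X';\mathbb C)$ is injective.

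Let $\nu_i$ be the pull-back to $U_\varepsilon$ of an area form of total mass one on $C_i$. Let $\chi_i$ be a cut-off function equal to $1$ near $C_i$. The connecting homomorphism
$$\delta(y):=\Big[d\sum_iy_i\chi_i\nu_i\Big]$$
identifies $K$ with the kernel of $H^3_c(Y;\mathbb R)\to H^3_{dR}(X;\mathbb R)$.

For $[\omega]\in R(X)$, choose $\omega$ with compact support in $Y$. Then $\sigma$ is closed near the curves, and hence
$$\operatorname{Re}\jmath[\omega]=\delta\rho[\omega]. \tag{1.2}$$
Moreover, for every closed $3$-form $\omega$ on $X'$, Stokes' theorem and integration along the spheres give
$$\int_{X'}\delta(y)\wedge\omega=\pm\sum_iy_i\,m_i(\omega). \tag{1.3}$$

Now let $[\omega]\in R(X')$. Its de Rham class is the opposite of its conjugate, so it lies in $F^2\cap\bar F^2$. Both $F^2$ and $\bar F^2$ are isotropic for the cup product. So $\omega$ is orthogonal to $F^2+\bar F^2$, and in particular to $\operatorname{Re}\jmath(J(X))$.

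By (1.2) and the surjectivity of $\rho$, the form $\omega$ is orthogonal to $\delta(y)$ for every $y$. Then (1.3) gives $m(\omega)=0$, and so $[\omega]\in J(X)$ by Claim 2.

The class $\operatorname{Re}\jmath[\omega]$ vanishes on $X'$, hence already in $H^3_c(Y)$. Therefore $[\omega]\in R(X)$ and $\rho[\omega]=0$. As $\rho$ is injective, $[\omega]=0$.

`Claim 4` – *The remaining assertions hold.*

By Claim 3, the real-linear map $\operatorname{Re}\colon J(X')\to H^3_{dR}(X';\mathbb R)$ is injective. Hence $F^2\cap\bar F^2=0$ in degree three, and
$$b_3\ge2h^{2,1}=\sum_{p+q=3}h^{p,q}.$$
So the Frölicher inequality is an equality in degree $3$. By $(*)$ and duality, it is an equality in degrees $1$ and $5$ as well. Every differential of the spectral sequence starts or ends in odd total degree, so all of them vanish.

It follows that $H^3_{dR}=F^2\oplus\bar F^2$, with $F^3=0$ and $F^1=H^3_{dR}$. Thus $H^3_{dR}$ is pure. In degrees $2$ and $4$ only $h^{1,1}$ and $h^{2,2}$ are non-zero, so these groups are pure too. ∎

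## 2. Curves in twistor spaces

In this section $\pi\colon Z\to M$ is a compact twistor space with $b^+(M)=0$. We show that lines detect $R(Z)$, and we use them to produce elliptic curves.

### 2.1. Periods over lines

The first lemma is part of the Penrose transform in [ES]. We include a direct proof.

**Lemma 2.1.** *Let $\omega$ be a $\bar\partial$-closed $(2,1)$-form on $Z$. Suppose that $\int_\ell\iota_v\omega=0$ for every fibre $\ell$ and every $v\in H^0(\ell,N)$. Then $\omega$ is $\bar\partial$-exact.*

*Proof.* Split $TZ$ into vertical and horizontal parts by the Levi Civita connection. Let $\tau$ be the tautological horizontal $(1,1)$-form, given by $\tau_z=\pi^*z$.

As the connection is torsion-free, $d\tau$ has exactly one vertical index. For vertical $w$ we have $\iota_wd\tau=\pi^*w$, which is of type $(2,0)+(0,2)$. By integrability, $d\tau$ has no $(3,0)$-part. So, locally,
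$$\partial\tau=\bar\vartheta\wedge\varphi,\qquad\bar\partial\tau=\vartheta\wedge\bar\varphi,$$
where $\vartheta$ is a vertical $(1,0)$-form, $\varphi$ is a horizontal $(2,0)$-form, and both are nowhere zero.

On a fibre $\ell$ we have the exact sequence
$$0\to\wedge^2N^*\to\Omega^2_Z|_\ell\to\Omega^1_\ell\otimes N^*\to0,$$
whose outer terms are $\mathcal O(-2)$ and $\mathcal O(-3)^2$. By the hypothesis and Serre duality, the class of $\omega$ in $H^1(\ell,\Omega^2_Z)$ comes from $H^1(\ell,\wedge^2N^*)\simeq\mathbb C$.

This last space is spanned by $\partial\tau|_\ell$. Indeed, $\partial\tau|_\ell$ is non-zero and $\mathrm{SO}(4)$-invariant. A $\bar\partial$-primitive would be unique, hence invariant, hence a nowhere zero section of $\mathcal O(-2)$.

Since $H^0(\ell,\Omega^2_Z)=0$, fibrewise primitives are unique and depend smoothly on the fibre. After subtracting a $\bar\partial$-exact form, we therefore have
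$$\omega=\psi\,\partial\tau+\omega_1,$$
where $\psi$ is a function on $M$ and $\omega_1$ does not involve $\bar\vartheta$.

For every function $h$ on $M$, only the terms containing both $\vartheta$ and $\bar\vartheta$ contribute to the integral below:
$$0=\int_Z\omega\wedge\bar\partial(h\tau)=\int_Zh\,\psi\;\bar\vartheta\wedge\varphi\wedge\vartheta\wedge\bar\varphi .$$
Hence $\psi=0$.

Thus $\omega|_\ell$ is a section of the tensor product of $\Omega^2_Z|_\ell$ with the bundle of horizontal $(0,1)$-forms. That bundle is $(T^*_{\pi(\ell)}M\otimes\mathbb C)/N^*\simeq\mathcal O(1)^2$, and $\bar\partial\omega=0$ says that the section is holomorphic. The tensor product is a sum of negative line bundles, so $\omega=0$. ∎

**Corollary 2.2.** *Let $n:=\dim_{\mathbb R}R(Z)$. There are lines $\ell_0,\dots,\ell_n$ such that the map*
$$R(Z)\to\mathbb R^n,\qquad[\omega]\mapsto\Big(\int_{\ell_j}\sigma-\int_{\ell_0}\sigma\Big)_{1\le j\le n},\qquad\text{where }d\sigma=\operatorname{Re}\omega,$$
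*is an isomorphism.*

*Proof.* The function $\ell\mapsto\int_\ell\sigma$ on $\mathcal M$ is determined by $[\omega]$ up to a constant. Its differential is $v\mapsto\operatorname{Re}\int_\ell\iota_v\omega^{2,1}$.

If this function is constant, then $\int_\ell\iota_v\omega^{2,1}=0$ for all $v$, by complex linearity. Lemma 2.1 then gives $[\omega]=0$. So, for fixed $\ell_0$, the functionals $[\omega]\mapsto\int_\ell\sigma-\int_{\ell_0}\sigma$ span the dual of $R(Z)$, and we select a basis among them. ∎

### 2.2. Elliptic and rational curves

Let $B$ be a smooth compact curve of genus at most one. We call $f\colon B\to Z$ *$k$-free* if $H^1(B,f^*TZ\otimes\mathcal A)=0$ for some line bundle $\mathcal A$ of degree $-k-1$. This condition is open. It implies the same vanishing for every line bundle of degree at least $-k$, because line bundles of positive degree on $B$ are effective.

The next lemma uses the smoothing technique of Kollár, Miyaoka and Mori [Ko].

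**Lemma 2.3.** *Let $A\subset Z$ be a finite union of compact curves.*

1. *Every conjugacy class of $\pi_1(Z)$ is the marking of a smooth $2$-free elliptic curve in $Z\setminus A$.*
2. *For every line $\ell$, the current $4[\ell]$ is a limit of smooth $2$-free elliptic curves in $Z\setminus A$. These curves are homologous to $4\ell$, and their loops are null-homotopic in $Z$.*
3. *Given distinct points $x_1,\dots,x_m$, with a tangent direction at each, there is a smooth $3$-free rational curve through them with these directions, which meets $A$ nowhere else.*

*Proof.* We first record a general position statement. Suppose $f$ is $(\deg D+2)$-free. Consider the manifold of deformations of $f$ that fix $f|_D$. Evaluation at two points of $B\setminus D$, or on the $1$-jet at one point, is a submersion on it. Since $\dim Z=3$, Sard's theorem shows that almost every such deformation restricts on $B\setminus D$ to an injective immersion avoiding $A\cup f(D)$.

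For (2), apply this with $D=0$ to a cover of $\ell$ of degree four by an elliptic curve. The bundle $f^*TZ$ is a sum of line bundles of degrees $8,4,4$, so $f$ is $2$-free.

Next, any two points of the universal covering $\tilde Z$ are joined by a chain of lines. Indeed, let $x\ne y$ lie on a fibre $\ell$. Since $H^1(\ell,N(-x-y))=0$, the lines through $y$ cover a neighbourhood of $x$. So the classes of chain-connected points are open, and $\tilde Z$ is connected.

For (1), join a point of $\tilde Z$ to its translate by the given element of $\pi_1(Z)$. This gives a map to $Z$ from a cycle of rational curves. For (3), take a map from a tree of rational curves, each mapping onto a line, whose image contains all the $x_i$.

In both cases, replace every component by a rational cover of large degree. In case (3), choose the covers ramified at smooth points $t_i$ lying over the $x_i$, and put $D=2\sum t_i$. In case (1), put $D=0$. For large degrees, $H^1(f^*TZ(-D))$ vanishes, and so does $H^1(f^*TZ(-(\deg D+3)t))$ for a smooth point $t$.

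By Proposition 0.2 we can smooth the nodes. In case (3) we can simultaneously move the vanishing differential at $t_i$ to a small non-zero vector in the prescribed direction. The new map is $(\deg D+2)$-free by semicontinuity, and general position turns it into the required embedding. In case (1), the loop around the cycle becomes a primitive class of the elliptic curve. ∎

**Lemma 2.4.** *Let $C\subset Z$ be a smooth $2$-free marked elliptic curve, and let $d:=\deg N_C$, so that $d>0$. There are $d$ distinct points of $C$, each with a direction transverse to $C$, with the following property. If a smooth curve $\Gamma$ meets $C$ exactly at these points, in these directions, then the strict transform of $C$ in the blow-up along $\Gamma$ is admissible.*

*Proof.* By $2$-freeness, $\mathcal Hom(L_1\oplus L_2,N_C)$ is globally generated and $N_C$ has positive degree. By Bertini's theorem, a general map $L_1\oplus L_2\to N_C$ has a determinant with $d$ simple zeros $x_i$. It identifies $L_1\oplus L_2$ with the sheaf of sections of $N_C$ whose value at each $x_i$ lies in a certain line $V_i\subset N_{C,x_i}$.

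Choose directions projecting onto the $V_i$. Locally we may write $C=\{y=z=0\}$ and $\Gamma=\{x=z=0\}$. The blow-up has the chart $z=xz'$, in which $\partial_{z'}=x\,\partial_z$. So the normal bundle of the strict transform is exactly the subsheaf above. ∎

## 3. Fundamental groups and the $\partial\bar\partial$-Lemma

We now prove the main theorem, show that it is optimal, and derive some consequences.

### 3.1. The realization theorem

**Theorem 3.1.** *Let $G$ be a finitely presented group. There is a compact complex threefold $X'$ with $\pi_1(X')\simeq G$ such that:*

1. *$X'$ satisfies $(*)$, its Frölicher spectral sequence degenerates at $E_1$, and $H^j_{dR}(X';\mathbb C)$ is pure for $j\ne1,5$;*
2. *$\Delta^2=\Delta^4=b_1(G)$, and $\Delta^k=0$ for every other $k$;*
3. *$X'$ admits a balanced metric.*

*Proof.* `Step 1` – *A twistor space.*

Take a finite presentation of $G$ with $g$ generators. Select $h$ relators whose exponent vectors form a basis of the rational span of all the exponent vectors. They define a group $G_1$ with $b_1(G_1)=b_1(G)=g-h$. The remaining relators $w_1,\dots,w_r$ are torsion in the abelianization of $G_1$.

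Let $M_0$ be the boundary of an orientable $5$-dimensional handlebody associated with the presentation of $G_1$. Then $\pi_1(M_0)=G_1$ and $\chi(M_0)=2(1-g+h)=2-2b_1(M_0)$. Hence $b_2(M_0)=0$.

By Theorem 0.1, some $M=M_0\,\#\,k\,\overline{\mathbb{CP}}{}^2$ is anti-self-dual. Since $b^+(M)=0$, its twistor space $Z$ satisfies $(*)$. Moreover $\pi_1(Z)=G_1$.

`Step 2` – *The curves.*

Take lines $\ell_0,\dots,\ell_n$ as in Corollary 2.2. By Lemma 2.3(2), choose disjoint $2$-free elliptic curves $C_0,\dots,C_n$ close to $4\ell_0,\dots,4\ell_n$, with arbitrary markings. If they are close enough, the map
$$R(Z)\to\mathbb R^n,\qquad[\omega]\mapsto\Big(\int_{C_j}\sigma-\int_{C_0}\sigma\Big)_{1\le j\le n} \tag{3.1}$$
is an isomorphism. Each $C_j$ has a normal bundle of degree $16$.

By Lemma 2.3(1), choose $2$-free elliptic curves $B_1,\dots,B_r$ marked by $w_1,\dots,w_r$, disjoint from each other and from the $C_j$.

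Lemma 2.4 provides points and directions on each of these curves. By Lemma 2.3(3), choose successively disjoint smooth rational curves $\Gamma_0,\dots,\Gamma_r$ such that:

- $\Gamma_0$ passes through the chosen points of all of $C_0,\dots,C_n$, with the chosen directions;
- for $i\ge1$, $\Gamma_i$ does the same for $B_i$;
- there are no other intersections with the elliptic curves.

Let $X$ be the blow-up of $Z$ along $\bigcup\Gamma_i$, with exceptional divisors $E_0,\dots,E_r$. It satisfies $(*)$, we have $\pi_1(X)=G_1$, and pull-back identifies $R(Z)$ with $R(X)$. The strict transforms of the $C_j$ and $B_i$ are admissible, and we denote them by the same letters.

`Step 3` – *Proof of (1).*

The $C_j$ are homologous in $Z$. In $X$, they satisfy $C_j\cdot E_0=16$ and $C_j\cdot E_i=0$ for $i\geq1$. So they have the same non-zero class in $H_2(X;\mathbb R)$. Each $B_i$ meets $E_i$ positively and misses the other exceptional divisors.

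Hence the only linear relations among the classes of these curves are $\sum c_j[C_j]=0$ with $\sum c_j=0$. The space $K$ of §1.2 is therefore $\mathbb R^n$, and $\rho$ is the isomorphism (3.1).

Let $X'$ be obtained by surgery along all the $C_j$ and $B_i$. The markings of the $C_j$ are trivial in $G_1$. So (1.1) gives
$$\pi_1(X')=G_1/\langle\!\langle w_1,\dots,w_r\rangle\!\rangle=G.$$
Proposition 1.2 gives (1).

`Step 4` – *Proof of (2).*

By (1) and §0.1, zigzags of length greater than one arise only from $H^1_{dR}$ and $H^5_{dR}$. Since $F^1H^1_{dR}=0$, the former gives $b_1(G)$ zigzags, each with arrows from bidegrees $(1,0)$ and $(0,1)$ to bidegree $(1,1)$.

Each of them adds $1$ to $b_1$, to $h_A^{1,0}$, to $h_A^{0,1}$ and to $h^{1,1}_{BC}$. So it adds $1$ to $\Delta^2$ and nothing to the other $\Delta^k$. The group $H^5_{dR}$ gives the $b_1(G)$ dual zigzags, and each of these adds $1$ to $\Delta^4$.

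`Step 5` – *Proof of (3).*

Suppose that $X'$ is not balanced. By [Mi, Theorem 4.7], there is a non-zero positive $(1,1)$-current $T$ which vanishes on all closed $(2,2)$-forms. In particular, $\partial\bar\partial T=0$. Let $Y\subset X'$ be the complement of the Hopf surfaces $H_i$. It is also the complement of the elliptic curves in $X$.

Every $x\in Y$ lies on a smooth rational curve in $Y$ with ample normal bundle. To see this, apply Lemma 2.3(3) at the image $y\in Z$ of $x$, with $A$ the union of all the curves of Step 2. If $y\in\Gamma_i$, choose a transverse direction that determines $x$. The normal bundle of the strict transform contains the normal bundle of the original curve twisted by $-y$, so it is ample.

Average the deformations of this curve against a smooth non-negative density with compact support. The result is a smooth closed positive $(2,2)$-form. It is strictly positive at $x$, since the deformations through $x$ have tangent directions filling an open set. Hence $T$ vanishes near $x$.

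So $T$ is supported on $\bigcup H_i$. By the support theorem for positive $\partial\bar\partial$-closed currents [AB], we have $T=\sum c_i[H_i]$ with constants $c_i\ge0$. Every class in $H^4_{dR}(X';\mathbb C)=F^2\cap\bar F^2$ is represented by a closed $(2,2)$-form, so this sum is null-homologous.

On the other hand, the meridian of $H_i$ is torsion in $H_1(Y;\mathbb Z)=H_1(X;\mathbb Z)$. So there is a $2$-cycle with non-zero intersection number with $H_i$ which misses the other Hopf surfaces. Hence every $c_i$ is zero, a contradiction. ∎

### 3.2. Optimality and consequences

**Proposition 3.2.** *A compact complex manifold without non-zero closed holomorphic $1$-forms has $\Delta^2\ge b_1$.*

*Proof.* The proof of the Angella–Tomassini inequality [AT] shows that $\Delta^2$ is at least the dimension of $(\operatorname{im}\partial\cap\operatorname{im}\bar\partial)/\operatorname{im}\partial\bar\partial$ in bidegree $(1,1)$. A closed $1$-form $\theta$ determines the element $\bar\partial\theta^{1,0}=-\partial\theta^{0,1}$ of this space.

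Suppose that this element is zero. Then, for some function $f$, both components of $\theta-df$ are closed. By hypothesis they vanish. So $H^1_{dR}$ injects into the space above. ∎

**Corollary 3.3.** *For a group $G$, the following are equivalent:*

1. *$G$ is finitely presented and has finite abelianization;*
2. *$G$ is the fundamental group of a compact $\partial\bar\partial$-manifold without non-zero holomorphic $1$-forms;*
3. *$G$ is the fundamental group of such a manifold which is, in addition, balanced and of dimension three.*

*Proof.* Theorem 3.1 and [AT] show that (1) implies (3), and (3) clearly implies (2). Under (2), we have $b_1=2h^{1,0}=0$, which gives (1). ∎

For example, the following groups all occur: free products of finite groups, the groups $\mathrm{SL}(n;\mathbb Z)$, and Higman's infinite group without non-trivial finite quotients. Every finitely presented group embeds in a finitely presented perfect group [BDM], so groups with unsolvable word problem occur as well.

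The threefolds we construct contain Hopf surfaces, so they do not lie in Fujiki's class $\mathcal C$. That a $\partial\bar\partial$-threefold can contain a surface violating the $\partial\bar\partial$-Lemma was shown by W. Liu and S. Rao [LR].

When $b_1>0$, Kähler restrictions do reappear. The following adapts a well-known argument of F. Campana [Ca].

**Proposition 3.4.** *For every compact $\partial\bar\partial$-manifold $X$, there are a compact Kähler manifold $W$ and an isomorphism $H^1_{dR}(W;\mathbb R)\simeq H^1_{dR}(X;\mathbb R)$ identifying the kernels of the cup products $\wedge^2H^1\to H^2$.*

*Proof.* Let $W$ be a Kähler resolution of the image of the Albanese map of $X$. Holomorphic $1$-forms on $W$ pull back injectively to $X$. So both groups $H^1$ are identified with $H^1$ of the Albanese torus.

Both kernels are sub-Hodge structures of the space of constant $2$-forms on that torus. Their $(2,0)$-parts agree, since $X$ dominates $W$.

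Let $\beta$ be a constant real $(1,1)$-form. If $\beta$ is exact on $W$, then it is exact on a modification of $X$, and hence on $X$.

Conversely, suppose that $\beta=i\partial\bar\partial u$ on $X$. Then $u$ is constant on the connected components of the fibres of the Albanese map. Averaging over these components gives a bounded function $v$ on a Zariski open subset of $W$ with $i\partial\bar\partial v=\beta$. Bounded pluriharmonic functions extend across analytic sets, so $v$ extends smoothly. Thus $\beta$ is exact on $W$. ∎

**Corollary 3.5.** *The fundamental group of a closed orientable $3$-manifold $N$ is the fundamental group of a compact $\partial\bar\partial$-manifold if and only if $N$ is a rational homology sphere.*

*Proof.* Sufficiency is Corollary 3.3. For necessity, recall that the kernel of $\wedge^2H^1\to H^2$ depends only on the fundamental group. A. Dimca and A. Suciu [DS] show, by comparing resonance varieties, that for $b_1(N)>0$ this kernel is never that of a compact Kähler manifold. Now apply Proposition 3.4. ∎

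The following problem is left open.

**Question 3.6.** Which groups with $b_1>0$ are fundamental groups of compact $\partial\bar\partial$-manifolds?
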